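# CLASSIFICATION OF SIMPLE $\mathbb Z^n$-GRADED LIE ALGEBRAS WITH BOUNDED MULTIPLICITIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal L$ be a simple $\mathbb Z^n$-graded complex Lie algebra whose homogeneous components have bounded dimension. We classify these algebras, for every $n$, when $\mathcal L$ is finitely generated, and also when $\mathcal L_0$ does not act nilpotently. Three families occur: multiloop algebras, the algebras $\mathfrak{sl}_p(Q)$ over quantum tori, and algebras of vector fields of Cartan type W, S or H. No root system, invariant form or Virasoro subalgebra is assumed, and $\mathcal L_0$ may be zero.

## 0. Introduction

### 0.1 The main result

Let $\Lambda\simeq\mathbb Z^n$. Call a $\Lambda$-graded complex Lie algebra $\mathcal L$ *simple graded* if it is not abelian and its only graded ideals are $0$ and $\mathcal L$. Call it *bounded* if $\sup\dim\mathcal L_\lambda<\infty$. We always suppose that its support generates $\Lambda$.

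For $n=1$, the bounded simple graded algebras are known from Mathieu's proof of Kac's conjecture [M]. For arbitrary $n$, Iohara and Mathieu [IM], following a question of Gelfand and Kirillov, determined those with $\dim\mathcal L_\lambda=1$ for all $\lambda$. That hypothesis excludes most multiloop algebras, the vector fields on a torus of dimension $\geq2$, and the sine algebra. Their proof starts from the eigenvalues of $\mathcal L_0$, whereas the sine algebra has $\mathcal L_0=0$.

We treat arbitrary bounded multiplicities and arbitrary supports, under the following condition.

$(\mathcal F)$ $\mathcal L$ contains a nonzero finitely generated graded subalgebra $H$ with $H=[H,H]$.

It holds if $\mathcal L$ is finitely generated. It also holds if some element of $\mathcal L_0$ is not locally ad-nilpotent (Lemma 20), hence for all the algebras considered in [IM].

**Main Theorem.** *Let $\mathcal L$ be a bounded simple graded Lie algebra satisfying $(\mathcal F)$. As a graded algebra, $\mathcal L$ is isomorphic to a multiloop algebra, to some $\mathfrak{sl}_p(Q)$, or to an algebra of Cartan type.*

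We do not know whether $(\mathcal F)$ can fail. For $n=1$ it cannot, by [M].

### 0.2 The three families

Let $\pi:\Lambda\to\bar\Lambda$ be a surjective morphism. For a $\bar\Lambda$-graded algebra $B$, put $\pi^*B=\bigoplus_\lambda B_{\pi(\lambda)}\otimes e^\lambda$.

*Multiloop algebras.* These are the $\pi^*\mathfrak s$, where $\mathfrak s$ is a finite-dimensional simple Lie algebra graded by $\bar\Lambda$.

*The algebras $\mathfrak{sl}_p(Q)$.* A *quantum torus* over a field $K$ is a graded associative algebra $Q=\bigoplus_{\gamma\in\Gamma}Ke^\gamma$, where $\Gamma$ is a subgroup of $\Lambda$ and each $e^\gamma$ is invertible. We write $e^\gamma e^{\gamma'}=\chi(\gamma,\gamma')e^{\gamma'}e^\gamma$. Given $p\geq1$ and $g_1,\dots,g_p\in\Lambda$, grade $M_p(Q)$ by $\deg E_{ij}e^\gamma=g_i-g_j+\gamma$, and put $\mathfrak{sl}_p(Q)=[M_p(Q),M_p(Q)]$. The sine algebra is the case $p=1$, $n=2$, $\chi$ generic.

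*Algebras of Cartan type.* Let $\mathfrak t=\operatorname{Hom}(\Lambda,\mathbb C)$, and write $\lambda(v)$ for the pairing of $\Lambda$ with $\mathfrak t$. Then $\operatorname{Der}\mathbb C[\Lambda]=\mathbb C[\Lambda]\otimes\mathfrak t$, with
$$[e^\lambda v,e^\mu w]=e^{\lambda+\mu}\big(\mu(v)w-\lambda(w)v\big).$$
Fix a subspace $V\subset\mathfrak t$ of dimension $m\geq1$. For $\lambda\in V^*$ define $X_\lambda\subset V$ in one of three ways:

- type W: $X_\lambda=V$;
- type S: $X_\lambda=\ker(\lambda+\rho)$, where $m\geq2$ and $\rho\in V^*$;
- type H: $X_\lambda=\{v:\lambda\wedge\iota_v\omega=0\}$, where $m\geq4$ and $\omega$ is a symplectic form on $V$.

In types W and H put $\rho=0$. The space $X=\bigoplus_{\lambda\in\Lambda}e^\lambda X_\lambda$ is a Lie algebra. Choose also a decomposition $\Lambda=\mathbb Z^k\oplus\Lambda'$, with $k\geq0$, and let
$$\mathcal O=\mathbb C[x_1,\dots,x_k]\otimes\mathbb C[\Lambda']\subset\mathbb C[\Lambda].$$
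We require that each $\partial/\partial x_i$ belongs to $X$. A simple graded algebra is *of Cartan type* if it is the smallest nonzero graded ideal of $X\cap\operatorname{Der}\mathcal O$ for such data.

The algebras $W_\pi$ of [IM] are of type W with $m=1$ or of type S with $m=2$.

### 0.3 Earlier work

The programme goes back to Kac [Ka]. The closest results are [M] and [IM], the latter extending a theorem of Yu [Y]. The lack of a classification for $n\geq2$ is pointed out in [AM].

Under hypotheses on roots, Zelmanov [Z1] described the simple Lie algebras with a finite $\mathbb Z$-grading. The alternative between multiloop algebras and $\mathfrak{sl}_p(Q)$ is known for Lie tori [BGK, N, ABFP]. For the algebras of Cartan type see [Bl, Kw, DZ], and for the sine algebra see [FFZ].

### 0.4 Plan of the paper

By [IM, Section 2], we have $\mathcal L=\pi^*L$ for a simple Lie algebra $L$ graded by a quotient $\bar\Lambda$ of $\Lambda$. If $\dim L<\infty$, then $\mathcal L$ is a multiloop algebra.

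Call $L$ *geometric* if, for some field $K\supset\mathbb C$, the $K$-algebra $K\otimes L$ has a proper subalgebra of finite codimension. The Main Theorem follows from the three theorems below, proved in Chapters I, II and III respectively.

### 0.5 The geometric case

**Theorem 1.** *If $L$ is geometric and infinite-dimensional, then $\mathcal L$ is of Cartan type.*

Cartan's classification describes a completion of $L$. Boundedness forces the operators of degree zero to have Poisson commuting symbols, and this produces coordinates in which every homogeneous element has the form $e^\lambda v$.

### 0.6 The non-geometric case

**Theorem 2.** *If $L$ is finitely generated and not geometric, then $\mathcal L\simeq\mathfrak{sl}_p(Q)$.*

Here an associative algebra has to be built from the bracket alone. Among the associative envelopes of $L$ of polynomial growth, we choose one having a relation of least degree. If it were essentially larger than $L$, a degeneration would give a prime ring on which $L$ acts by derivations. These derivations would be inner, and would define an envelope with a relation of smaller degree. This descent is the Main Lemma (Lemma 13).

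### 0.7 Removing finite generation

**Theorem 3.** *If $\mathcal L$ satisfies $(\mathcal F)$ and $L$ is not geometric, then $\mathcal L\simeq\mathfrak{sl}_p(Q)$.*

### 0.8 Sources of the tools

We use Cartan's theorem on primitive Lie algebras and ring-theoretic theorems of Martindale, Kharchenko, Levitzki, Herstein and Brešar. Each is stated where it is needed. The classifications of [M] and [IM] are not used.

The link between identities and subalgebras of finite codimension is a theme of Razmyslov [R]. Passing from an identity to its Poisson symbol is as in Farkas [Fa]. Bounding the length of products by polarization, as in Lemma 12, is a method of Zelmanov; compare [Z2].

### 0.9 Fields

All auxiliary fields contain $\mathbb C$. We use that a nonzero countably generated commutative $\mathbb C$-algebra has a homomorphism to $\mathbb C$. We fix a nonprincipal ultrafilter on the positive integers and write ${}^*Y$ for the ultrapower of $Y$.

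# Chapter I. Algebras of vector fields

## 1. Conventions and first lemmas

Throughout, $\mathcal L$ is bounded and simple graded, $\dim\mathcal L_\lambda\leq d$, and $U=U(\mathcal L)$. A *closed word* is a finite sequence of nonzero homogeneous elements whose degrees add up to $0$.

**Lemma 1.** *(i) The support of $\mathcal L$ generates $\Lambda$ as a monoid.*

*(ii) Let $\mathcal Y$ be a set of nonzero homogeneous elements meeting every nonzero component. If $\phi:\mathcal Y\to\mathbb C$ has sum zero on every closed word, there is $\theta\in\mathfrak t$ with $\phi(y)=\lambda(\theta)$ for all $y\in\mathcal Y\cap\mathcal L_\lambda$.*

*Proof.* If $\mathcal L_\lambda\neq0$, choose $\mu$ with $[\mathcal L_\lambda,\mathcal L_\mu]\neq0$. By simplicity $\mathcal L_\mu\subset U\mathcal L_{\lambda+\mu}$, so $-\lambda$ is in the monoid.

For (ii), define $\lambda(\theta)$ as the sum of $\phi$ on a word of degree $\lambda$. Appending a fixed word of degree $-\lambda$ shows that this is well defined. ∎

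The algebra $L$ has countable dimension, so its centroid is $\mathbb C$. By the density theorem, for any commutative $\mathbb C$-algebra $Z$,

**(1.1)** the ideals of the $Z$-algebra $Z\otimes L$ are the $\mathfrak z\otimes L$, with $\mathfrak z$ an ideal of $Z$.

For the grading by the lattice $\Lambda_1=\bar\Lambda/\mathrm{torsion}$, the algebra $L$ is itself bounded and simple graded.

**Lemma 2.** *Let $L$ act by derivations on a field $\mathbb F$. Then the kernel of $\mathbb F\otimes L\to\operatorname{Der}\mathbb F$ is a subalgebra for the $\mathbb F$-bilinear bracket.*

*Proof.* If $a=\sum f_i\otimes y_i$ and $b=\sum g_j\otimes z_j$ act by zero, so does their commutator as derivations. That commutator is $\sum f_ig_j[y_i,z_j]+\sum a(g_j)z_j-\sum b(f_i)y_i$, and the last two sums vanish. ∎

## 2. Symbols of degree zero

Let $I\subset U$ be the annihilator of the adjoint module, and let $\operatorname{gr}I\subset\operatorname{Sym}\mathcal L$ be its ideal of symbols.

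**Lemma 3.** *Let $\sigma$ be a Poisson morphism from $\operatorname{Sym}\mathcal L$ to a domain, with $\sigma(\operatorname{gr}I)=0$. Then the image $\mathcal P_0$ of the component of $\Lambda$-degree $0$ is Poisson commutative.*

*Proof.* Let $u,v_1,\dots,v_d\in U_0$. The operators $1,u,\dots,u^d$ are linearly dependent on each $\mathcal L_\mu$. So $I$ contains
$$\sum_s\operatorname{sgn}(s)\,u^{s(0)}v_1u^{s(1)}\cdots v_du^{s(d)},$$
where $s$ runs over the permutations of $\{0,\dots,d\}$. By Vandermonde's formula this element is obtained, up to sign, by applying
$$\prod_{1\leq i\leq j\leq d}(D_i+\dots+D_j)$$
to $v_1\otimes\dots\otimes v_d$ and multiplying out. Here $D_i$ is $\operatorname{ad}u$ in the $i$-th factor.

Take symbols. The same expression vanishes for all $v_i\in\mathcal P_0$ when $\operatorname{ad}u$ is replaced by the Poisson bracket $D$ with the image of the symbol of $u$. Take every $v_i$ equal to $v^k$, with $v\neq0$, and divide by $v^{dk}$. We get a polynomial in $k$ whose coefficient in degree $d(d+1)/2$ is a positive multiple of $(Dv/v)^{d(d+1)/2}$. Hence $Dv=0$. ∎

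## 3. Flat coordinates

For the rest of this chapter, $L$ is geometric and infinite-dimensional.

Let $W_m=\operatorname{Der}\mathbb C[[x_1,\dots,x_m]]$. A subalgebra of codimension $m$ of a Lie algebra is the isotropy of a transitive homomorphism to $W_m$, over any field of characteristic zero [GS]. We use Cartan's theorem in the following form; see [G], and [Mo] for the derivations.

**(C)** Let $\hat L\subset W_m$ be closed, transitive and infinite-dimensional. Suppose that its isotropy subalgebra is maximal and that $[\hat L,\hat L]$ is dense. Then $\hat L$ is $W_m$, or the algebra of all fields preserving a volume form ($m\geq2$), a symplectic form ($m\geq4$), or a contact distribution ($m\geq3$). It has no nontrivial closed ideals. Each continuous derivation of $\hat L$ is the bracket with a unique element of $W_m$, which multiplies the form by a constant or preserves the distribution.

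In all four cases the isotropy has an open orbit on the cotangent space at $0$.

**Lemma 4.** *There is a homomorphism $\mathcal L\to W_m$, $y\mapsto\bar y$, whose image has closure $\hat L$ as in (C), and such that each nonzero $\mathcal L_\lambda$ contains some $y$ with $\bar y(0)\neq0$.*

*Proof.* Let $m$ be the least codimension of a proper subalgebra of some $K\otimes L$. Then $L$ acts faithfully on $\mathbb F=\operatorname{Frac}K[[x_1,\dots,x_m]]$.

Choose $y_1,\dots,y_m\in L$ forming a frame, and let $\phi:L\to\mathbb F^m$ give the coordinates in this frame. By Lemma 2, the kernel of $\mathbb F\otimes L\to\mathbb F^m$ is a subalgebra. This is a polynomial condition on the values of $\phi$.

Adjoin to $\mathbb C$ the coordinates of a homogeneous basis of $L$, and the inverses of those which are nonzero. Map the resulting algebra to $\mathbb C$. We get a subalgebra of codimension $m$ in $L$ containing no basis vector. It is maximal by the choice of $m$. Compose the corresponding homomorphism with $\mathcal L\to L$. ∎

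Let $\sigma:\operatorname{Sym}\mathcal L\to\mathbb C[[x]][\xi]$ be the Poisson morphism with $\sigma(y)=\xi(\bar y)$, where $\xi$ is the cotangent variable.

Call a linear form on $\mathcal L$ *continuous* if it depends only on a finite jet of $\bar y$. Each $\theta\in\mathfrak t$ is a derivation of $\mathcal L$, acting on $\mathcal L_\lambda$ by $\lambda(\theta)$. Let $V\subset\mathfrak t$ consist of the $\theta$ for which there is $\bar\theta\in W_m$ with $\overline{\theta y}=[\bar\theta,\bar y]$ for all $y$.

**Lemma 5.** *(i) $\sigma(\operatorname{gr}I)=0$.*

*(ii) Let $\theta\in\mathfrak t$. If $\psi$ and $\psi\circ\theta$ are continuous for some $\psi\neq0$, then $\theta\in V$.*

*Proof.* (i) Let $u\in I$ have PBW degree $j$, and write $\sigma(u)$ for the image of its symbol. By density, $u$ kills $\hat L$.

In the first three cases of (C), take standard coordinates and any covector $\xi\neq0$. Then $\hat L$ contains $\xi(x)^jv$ for some constant vector $v\neq0$. Applying $u$ and evaluating at $0$ gives $j!\,\sigma(u)(0,\xi)v=0$. In the contact case, Hamiltonians identify $\hat L$ with $\mathbb C[[x]]$, and $\operatorname{ad}\bar y$ becomes $\bar y$ plus a function. We then apply $u$ to $\xi(x)^j$.

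So all these symbols vanish at $x=0$. They are stable under the transitive algebra $\mathcal L$, hence they vanish identically.

(ii) We have $\psi\circ\operatorname{ad}y\circ\theta=\psi\circ\theta\circ\operatorname{ad}y-\psi\circ\operatorname{ad}(\theta y)$. Therefore the continuous $\psi$ with $\psi\circ\theta$ continuous form a submodule of the continuous dual of $\hat L$. That module is simple. So $\theta$ induces a continuous derivation of $\hat L$, and (C) applies. ∎

**Lemma 6.** *We have $\dim V=m$, and $\mathcal L$ is a graded subalgebra of an algebra $X$ of type W, S or H attached to $V$. The completion $\hat L$ contains $e^\lambda X_\lambda$ for every $\lambda\in V^*$.*

*Proof. Step 1: the fields $\bar\theta$, $\theta\in V$, are transitive.* Let $y_1,\dots,y_j$ be a closed word with all $\bar y_i(0)\neq0$, and put $\Psi=\prod\sigma(y_i)$. For $\xi$ outside countably many hyperplanes, we have $\Psi(0,\xi)\neq0$, and the homogeneous $y$ with $\xi(\bar y(0))\neq0$ meet every nonzero component.

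By Lemmas 3 and 5(i), the function $\{\Psi,\sigma y\}(0,\xi)/\xi(\bar y(0))$ has sum zero on closed words. By Lemma 1 and linearity, there is $\theta\in\mathfrak t$ with
$$\{\Psi,\sigma y\}(0,\xi)=\xi\big(\overline{\theta y}(0)\big)\qquad(y\in\mathcal L).$$
The left side is continuous, so $\theta\in V$. Then $\Psi-\xi(\bar\theta)$ has zero bracket with every $\sigma y$ at $(0,\xi)$. For $\xi$ in the open orbit, its differential therefore vanishes at $(0,\xi)$. This gives
$$\bar\theta(0)=\Psi(0,\xi)\sum_i\frac{\bar y_i(0)}{\xi(\bar y_i(0))}.$$

Suppose that a covector $\alpha$ kills every $\bar\theta(0)$. Then $\sum_i\alpha(\bar y_i(0))/\xi(\bar y_i(0))$ is the zero rational function of $\xi$. The terms with $\bar y_i(0)$ proportional to $\bar y_1(0)$ are all equal, and they are the only ones with a pole along $\xi(\bar y_1(0))=0$. Thus $\alpha(\bar y_1(0))=0$. As $y_1$ is arbitrary, $\alpha=0$.

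*Step 2.* The map $\theta\mapsto\bar\theta$ is injective, and its image is abelian and transitive. So $\dim V=m$, and we may identify the formal disc with the completion of $V$ at $0$, the $\bar\theta$ being the constant fields. For $y\in\mathcal L_\lambda$ we then have $\bar y=e^\lambda v$ with $v\in V$. This embeds $\mathcal L$ in $\mathbb C[\Lambda]\otimes V$.

A translation invariant distribution is integrable, so the contact case does not occur. A volume or symplectic form which translations multiply by constants has the form $e^\rho\omega$, with $\omega$ constant. In the symplectic case, closedness gives $\rho\wedge\omega=0$, so $\rho=0$. ∎

Write $\mathcal L_\lambda=e^\lambda V_\lambda$. The last assertion of Lemma 6 has the following consequence.

**(3.1)** An identity, polynomial in $\lambda\in V^*$ and linear in $v$, which holds for all $e^\lambda v\in\mathcal L$, holds for all $\lambda\in V^*$ and $v\in X_\lambda$.

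Indeed, such an identity says that a continuous form vanishes. In particular, the support is Zariski dense in $V^*$.

## 4. Generic components

For any $\mu\in V^*$, the element $e^\lambda v\in\mathcal L$ maps $X_\mu$ to $X_{\mu+\lambda}$ by $w\mapsto\mu(v)w-\lambda(w)v$. So $X_\mu$ is a $U_0$-module.

**Lemma 7.** *The module $X_\mu$ is simple for all $\mu$ in a nonempty Zariski open subset of $V^*$.*

*Proof.* Only type W with $m\geq2$ and type S with $m\geq3$ need a proof. By Burnside's theorem, simplicity is an open condition on $\mu\neq-\rho$. Assume that it never holds.

Fix $\xi\in V^*$ vanishing on no nonzero $V_\lambda$, and let $\mathcal Y=\{e^\lambda v\in\mathcal L:\xi(v)\neq0\}$. Choose proper nonzero submodules $E_s\subset X_{s\xi}$ which converge to some $E$, for a sequence $s\to\infty$.

We shall find $w\in V\setminus0$, $\alpha\in V^*$ and $c\in\mathbb C$ such that
$$\phi(e^\lambda v)=\lambda(w)\,(\alpha+c\lambda)(v)/\xi(v)$$
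has sum zero on the closed words in $\mathcal Y$. Moreover, $c\neq0$ or $\alpha\notin\mathbb C\xi$; and $c=0$ in type S.

*First case: $E\neq\ker\xi$.* This always holds in type S. A closed word $(e^{\lambda_i}v_i)$ acts on $X_{s\xi}$ as a nonzero multiple of
$$1-s^{-1}\sum_i\frac{v_i\otimes\lambda_i}{\xi(v_i)}+O(s^{-2}).$$
So the sum preserves $E$. Take $w\in E\setminus0$, $\alpha\in E^\perp\setminus\mathbb C\xi$ and $c=0$.

*Second case: $E=\ker\xi$.* Write $E_s=\ker(s\xi+\eta_s)$, where $\eta_s=o(s)$ lies in a fixed complement of $\mathbb C\xi$. The element $e^\lambda v$ carries $\ker(\mu+\eta)\subset X_\mu$ to $\ker(\mu+\lambda+\eta')$, where
$$\eta'=\eta+\frac{(\eta+\lambda)(v)}{(\mu-\lambda)(v)}\,\lambda.$$
A closed word therefore changes $\eta_s$ by
$$s^{-1}\sum_i\frac{(\eta_s+\lambda_i)(v_i)}{\xi(v_i)}\lambda_i+O\big(s^{-2}(1+|\eta_s|)\big).$$
This change must be proportional to $s\xi+\eta_s$. Multiply it by $s/(1+|\eta_s|)$, and let $(\alpha,c)$ be a limit point of $(\eta_s,1)/(1+|\eta_s|)$. Any nonzero $w\in\ker\xi$ then works.

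*Conclusion.* By Lemma 1 there is $\theta\in\mathfrak t$ such that
$$\lambda(w)(\alpha+c\lambda)(v)=\lambda(\theta)\xi(v)\qquad(e^\lambda v\in\mathcal L).$$
By Lemma 5(ii), $\theta\in V$. By (3.1), the identity holds for all $\lambda\in V^*$ and $v\in X_\lambda$.

In type W this forces $c=0$ and $\lambda(w)\alpha=\lambda(\theta)\xi$ for all $\lambda$. In type S, the form $\lambda(w)\alpha-\lambda(\theta)\xi$ is proportional to $\lambda+\rho$. Since $m\geq3$, it vanishes for generic $\lambda$. In both cases $c=0$ and $\alpha\in\mathbb C\xi$, a contradiction. ∎

## 5. The support, and the proof of Theorem 1

We need two facts about the bracket.

**(5.1)** The map $\operatorname{ad}(e^\lambda v)$ is injective on $e^\mu V$ unless $\mu(v)\in\{0,\lambda(v)\}$.

**(5.2)** If $\nu+\rho$ and $\nu+2\rho$ are nonzero in $V^*$, then $[e^\lambda X_\lambda,e^{\nu-\lambda}X_{\nu-\lambda}]\neq0$ for all $\lambda$ outside an affine hyperplane of $V^*$.

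The first is clear. In type W, the second follows from $[e^\lambda v,e^\mu v]=(\mu-\lambda)(v)e^{\lambda+\mu}v$.

In type H, and in type S with $m=2$, let $\sharp:V^*\to V$ be the symplectic isomorphism and put $E_\lambda=e^\lambda(\lambda+\rho)^\sharp$. Then $[E_\lambda,E_{\nu-\lambda}]=\pm\omega(\lambda+\rho,\nu+2\rho)E_\nu$. In type S with $m>2$, restrict to a plane of $V$ on which $\nu+\rho$ and $\nu+2\rho$ are nonzero.

Choose finitely many nonzero $e^{\lambda_i}v_i\in\mathcal L$ whose degrees generate $\Lambda$ as a monoid, scaled so that $\operatorname{Re}v_i\neq0$. The hyperplanes $\operatorname{Re}v_i=0$ cut $\Lambda\otimes\mathbb R$ into open *chambers*. The *depth* of a point is its distance to these hyperplanes.

**Lemma 8.** *There is a convex cone $\mathcal C$, the closure of a nonempty union of chambers, such that for $\mu\in\Lambda$ of large depth, $V_\mu=X_\mu$ if $\mu\in\mathcal C$ and $V_\mu=0$ otherwise.*

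*Proof.* Each basis vector of $\Lambda$, and its negative, is a sum of $\lambda_i$. By (5.1), $\dim V_\mu$ is therefore constant on the deep part of each chamber. So is $\dim X_\mu$. That part is Zariski dense in $V^*$, so by Lemma 7 we have $V_\mu=X_\mu$ throughout or $V_\mu=0$ throughout.

Since the support is Zariski dense, it contains points $\mu$ for which the $\mu(v_i)$ avoid any given finite set. By (5.1) it contains arbitrarily large balls. So some chamber is of the first kind.

Let $\lambda_0,\mu_0$ lie in chambers of the first kind, with $\lambda_0+\mu_0$ in a chamber. Apply (5.2) to a large multiple of $\lambda_0+\mu_0$. It shows that this last chamber is of the first kind too, which proves convexity. ∎

**Lemma 9.** *The algebra $\mathcal O=\mathbb C[\mathcal C\cap\Lambda]$ is stable under $\mathcal L$. It can be written $\mathbb C[x_1,\dots,x_k]\otimes\mathbb C[\Lambda']$ in such a way that all $\partial/\partial x_i$ lie in $\mathcal L$.*

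*Proof. Step 1.* Let $\ell\geq0$ define a facet of $\mathcal C$. Let $e^\lambda v\in\mathcal L\setminus0$ have $\ell(\lambda)<0$; such elements exist by Lemma 1.

Fix a large $D$, and then $J$ with $2D+J\ell(\lambda)<-D$. Consider the lattice points $\mu$ with $D\leq\ell(\mu)\leq2D$ which lie along the facet, very far from the other hyperplanes. For these, $V_\mu\neq0$ and $V_{\mu+J\lambda}=0$. By (5.1), $\mu(v)\in\{j\lambda(v):|j|\leq J\}$.

So $v$ is bounded on these points, and hence $v\in\mathbb C\ell$. Their differences generate $\Lambda$, so $\ell(\Lambda)=\mathbb Z\ell(\lambda)$. Normalize $\ell$ so that $\ell(\Lambda)=\mathbb Z$. We have shown that an element on which $\ell$ is negative has $\ell(\lambda)=-1$ and $v\in\mathbb C\ell$. It follows that $\mathcal L$ preserves $\mathcal O$.

*Step 2.* No graded ideal $\mathfrak a\neq0,\mathcal O$ is stable under $\mathcal L$. Otherwise $\{y:y(\mathcal O)\subset\mathfrak a^j\}$ would be a graded ideal of $\mathcal L$ containing all sufficiently deep components. Then $\mathcal L(\mathcal O)\subset\bigcap_j\mathfrak a^j=0$, which is absurd.

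The ideal of the singular locus is stable under all derivations [Se]. So the affine toric variety $\operatorname{Spec}\mathcal O$ is smooth, and $\mathcal O=\mathbb C[x_1,\dots,x_k]\otimes\mathbb C[\Lambda']$. The facets correspond to the fields $x_i\partial_i$, where $\partial_i=\partial/\partial x_i$.

*Step 3.* Let $\mathcal J$ be the set of $i$ such that $e^{\gamma_i}\partial_i\in\mathcal L$ for some $\gamma_i\in\Lambda'$. If $\mathcal J\neq\{1,\dots,k\}$, the ideal $(x_i:i\notin\mathcal J)$ is not stable. By Step 1, $\mathcal L$ then contains some $x^\beta e^\gamma\partial_i$ with $i\notin\mathcal J$, where $x^\beta$ involves only the $x_j$ with $j\in\mathcal J$. Brackets with the $e^{\gamma_j}\partial_j$ remove $x^\beta$, so $i\in\mathcal J$. This is a contradiction. Finally, replace $x_i$ by $e^{-\gamma_i}x_i$. ∎

*Proof of Theorem 1.* For large $r$, let $\mathcal N_r\subset\mathcal L$ be the subalgebra generated by the spaces $(\operatorname{ad}\partial)^\alpha(e^\mu X_\mu)$. Here $\alpha\in\mathbb N^k$, and $\mu\in\mathcal C$ has depth $\geq r$.

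Let $z\in X\cap\operatorname{Der}\mathcal O$. Only finitely many $(\operatorname{ad}\partial)^\beta z$ are nonzero, and
$$[z,(\operatorname{ad}\partial)^\alpha y]=\sum_\beta\pm\binom\alpha\beta(\operatorname{ad}\partial)^{\alpha-\beta}\big[(\operatorname{ad}\partial)^\beta z,y\big].$$
Hence $[z,\mathcal N_r]\subset\mathcal N_{r-r(z)}$ for some constant $r(z)$. So $\mathcal N=\bigcap_r\mathcal N_r$ is a graded ideal of $X\cap\operatorname{Der}\mathcal O$ contained in $\mathcal L$.

Fix a deep $\nu\in\mathcal C\cap\Lambda$, and put $\nu_j=\nu+j\deg(x_1\cdots x_k)$. Given $r$, the set $\mathcal C\cap(\nu_j-\mathcal C)$ contains balls as large as we wish when $j$ is large. By (5.2), $\mathcal N_r$ is then nonzero in degree $\nu_j$. Applying $(\operatorname{ad}\partial_1\cdots\operatorname{ad}\partial_k)^j$ and (5.1), it is nonzero in degree $\nu$.

Since $\dim\mathcal L_\nu<\infty$, we get $\mathcal N\neq0$. Thus $\mathcal L=\mathcal N$ is an ideal. Its centralizer is zero by density, so every nonzero graded ideal contains it. ∎

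# Chapter II. The non-geometric case

In this chapter $L$ is not geometric, hence infinite-dimensional. In Sections 7–10 it is finitely generated, and $\Lambda$ denotes the lattice $\Lambda_1$ by which it is graded.

## 6. Matrices over quantum tori

Let $K$ be algebraically closed and $A=M_p(Q)$. After conjugating by a diagonal matrix, we may assume $g_i=g_j$ whenever $g_i-g_j\in\Gamma$. Then $A_0\subset M_p(K)$ is a product of matrix algebras.

The centre $Z$ of $A$ is spanned by the $e^\gamma$ with $\chi(\gamma,\cdot)=1$. We have $A=Z\oplus[A,A]$. The coefficient of $1$ in this decomposition defines a nondegenerate trace form.

**Lemma 10.** *(i) A graded unital $K$-algebra with finite-dimensional components and a faithful simple graded module is isomorphic to some $M_p(Q)$.*

*(ii) Let $\gamma\in\Gamma$, and let $z:\Lambda\to K^*$ be a character extending $\chi(\gamma,\cdot)$. Then $\epsilon=\operatorname{diag}(z(g_i))e^\gamma$ satisfies $\epsilon x=z(\deg x)x\epsilon$ for all homogeneous $x\in A$.*

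*(iii) If $A$ has an anti-automorphism $*$ preserving degrees, then $\chi^2=1$.*

*Proof.* (i) The graded commutant $Q$ of the module is a graded division algebra with $Q_0=K$, so it is a quantum torus. By the graded density theorem, $j$ homogeneous vectors independent over $Q$ give $j$ independent elements of degree $0$ in the algebra. So the module has finite rank, and density gives the result.

Assertion (ii) is a direct computation. For (iii), we have $\epsilon^*x=z(\deg x)^{-1}x\epsilon^*$. So conjugation by $\epsilon(\epsilon^*)^{-1}\in A_0$ acts through $z^2$. Since $A_0$ commutes with $Q$, the character $z^2$ is trivial on $\Gamma$. ∎

## 7. Small envelopes

Let $\tilde L$ be the universal central extension of $L$. It is graded and perfect, and it is generated by a finite set $S$ of noncentral homogeneous elements. So $\tilde L=\sum_{s\in S}[s,\tilde L]$.

Lift an ordered homogeneous basis of $L$ to homogeneous elements $x_i\in\tilde L$. For a multi-index $\alpha$, put $m_\alpha=\prod_ix_i^{\alpha_i}/\alpha_i!$. The multi-index of $x_i$ is denoted by $e_i$.

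An *envelope* is a unital algebra $A$ over some field $K$, with a nonzero Lie homomorphism $\tilde L\to A$ whose image generates $A$. The $K$-span $\mathfrak g$ of the image is a perfect central extension of $K\otimes L$. We use the following notation.

- $A^t$ is spanned by the products of at most $t$ elements of $S$.
- $\mathfrak g^t$ is spanned by the *commutators* $[s_1,[s_2,\dots,s_i]]$, with $s_j\in S$, of *length* $i\leq t$.
- $F_j=(K+\mathfrak g)^j$.
- $A_+=A\mathfrak g$ is the ideal generated by $\mathfrak g$.

The envelope is *small* if $\dim A^t$ is bounded by a polynomial in $t$. It is *integral* if there is $q$ with $s^q\in F_{q-1}$ for all $s\in S$.

**Lemma 11.** *Small envelopes are integral. So is the algebra generated by $\operatorname{ad}L$ in $\operatorname{End}L$.*

*Proof.* Suppose that the symbol of some $s$ is not nilpotent in the commutative Poisson algebra $\operatorname{gr}_FA$. Choose a minimal prime avoiding it. Minimal primes are stable under derivations [D, 3.3.2], so the quotient is a Poisson domain. Let $\mathbb F$ be its fraction field.

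Since $\mathfrak g$ is perfect, $L$ acts nontrivially on $\mathbb F$. By Lemma 2, it suffices to show that this action has finite rank, for then $L$ would be geometric.

If $A$ is small, $\mathbb F$ has finite transcendence degree over $K$, because ordered monomials in elements with algebraically independent symbols are linearly independent. So the rank is finite.

In the second case, the symbols of $\Lambda$-degree $0$ generate a Poisson commutative subfield $\mathbb F_0$, by Lemma 3. By Lemma 1, $\mathbb F$ is generated over $\mathbb F_0$ by $n$ elements. So the rank is at most $2n$. ∎

**Lemma 12.** *If $A$ is integral, there are integers $k,c$ such that $A^t\subset(K+\mathfrak g^{ct})^k$ for all $t$. If moreover the centre of $\mathfrak g$ lies in $K$, then $A$ is small.*

*Proof.* Consider products of commutators, and define the length of a product as the sum of the lengths of its factors. Choose $c_0$ so that each $s^q$ is a combination of products with fewer than $q$ factors and length $\leq c_0$. Put $k=2q|S|$.

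We claim that a product with $j\geq k$ factors and length $t$ is a combination of products with fewer than $j$ factors and length $\leq t+c_0$. Modulo these, the order of the factors is irrelevant.

There is $s\in S$ such that $q$ of the factors are equal to $s$, or $q$ of them have the form $[s,z_1],\dots,[s,z_q]$. In the first case we use the relation for $s^q$.

In the second case we apply $\operatorname{ad}z_1\cdots\operatorname{ad}z_q$ to that relation. Modulo the allowed terms, this expresses $q!\prod_i[s,z_i]$ through products of the same length with $q$ factors, at least one of which is $s$. The claim follows by downward induction on the number of factors lying in $S$.

Applying the claim at most $t$ times gives the inclusion, with $c=1+c_0$. If the centre of $\mathfrak g$ lies in $K$, then $\dim\mathfrak g^t=O(t^n)$ because $L$ is bounded. So $A$ is small. ∎

By these two lemmas, $\operatorname{ad}L$ generates a small envelope in which the $m_\alpha$ are linearly dependent. We may therefore make the following definition.

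**Definition.** $N$ is the least integer such that, in some small envelope over some field, the $m_\alpha$ with $|\alpha|\leq N$ are linearly dependent.

## 8. The Main Lemma

Let $\bar R$ be a prime ring of characteristic zero, $\mathcal Q$ its symmetric Martindale quotient ring, and $C$ the centre of $\mathcal Q$, which is a field. We use two theorems; see [Kh] and [BMM, Chapters 2 and 7].

**(Martindale)** If $q_1,\dots,q_p\in\mathcal Q$ are $C$-independent, there are $a_l,b_l\in\bar R$ such that $\sum_la_lq_ib_l$ is zero for $i>1$ and nonzero for $i=1$. In particular, $\mathcal Q\otimes_C\mathcal Q^{op}$ embeds in the space of maps $\bar R\to\mathcal Q$.

**(Kharchenko)** Let $D_1,D_2,\dots$ be derivations of $\bar R$ which are $C$-independent modulo the inner derivations of $\mathcal Q$. Then the ordered monomials in the $D_i$, as maps $\bar R\to\mathcal Q$, are independent over $\mathcal Q\otimes_C\mathcal Q^{op}$.

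Now let $R$ be a unital $K$-algebra, and $\delta:L\to\operatorname{Der}_KR$ a homomorphism whose image generates a small envelope. Put $\delta_\alpha=\delta(m_\alpha)$. Let $P$ be a prime ideal of $R$ which does not contain $\delta(L)R$, and let $G$ be an $R$-bimodule. An element of $G$ is *torsion* if it is killed on the left by a two-sided ideal not contained in $P$.

**Lemma 13 (Main Lemma).** *Let $(n_\beta)$ be a finitely supported family in $G$ such that*
$$n_\beta r=\sum_\gamma\delta_\gamma(r)\,n_{\beta+\gamma}\qquad(r\in R).\tag{8.1}$$
*Assume that $n_0=0$, and that $n_\beta=0$ for $|\beta|\geq N'$, where $N'\leq N$. Then $n_\beta$ is torsion whenever $|\beta|=N'-1$.*

*Proof.* By Lemma 11, for each $s\in S$ the operator $\delta(s)^q$ is a $K$-combination of products of fewer than $q$ elements of $\delta(L)$. Call this relation $(*)$.

*Step 1: $P$ is stable.* Let $a\in P$ and $r_i\in R$. Apply $(*)$ to $ar_1ar_2\cdots a$, with $q$ factors $a$. Products of fewer than $q$ derivations send this element into $P$. So $q!\,(\delta(s)a)r_1(\delta(s)a)\cdots(\delta(s)a)\in P$, and hence $\delta(s)a\in P$. Therefore $L$ acts on $\bar R=R/P$, and the action is nontrivial.

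*Step 2: a new small envelope.* Suppose that $D_1=\delta(s)$ is not inner in $\mathcal Q$. Complete it, by elements of $\delta(L)$, to a basis of $C\delta(L)$ modulo inner derivations. Then $(*)$ expresses $D_1^q$ through ordered monomials of degree $<q$. This contradicts Kharchenko's theorem.

So all of $\delta(L)$ is inner. The resulting homomorphism $L\to\mathcal Q/C$ lifts to $\iota:\tilde L\to\mathcal Q$, which sends the centre to $C$. Let $A'$ be the $C$-algebra generated by $\iota(\tilde L)$.

By Martindale's theorem, $(*)$ holds in $A'\otimes_CA'^{op}$, with $\delta(x)$ replaced by $\iota(x)\otimes1-1\otimes\iota(x)$. Apply $\mathrm{id}\otimes\psi$, where $\psi$ is a $C$-linear form with $\psi(1)=1$. This shows that $A'$ is integral. By Lemma 12 it is small. By the definition of $N$,

**(8.2)** the $\iota(m_\alpha)$ with $|\alpha|<N$ are $C$-independent.

*Step 3.* Let $n_{\beta_1}\neq0$ with $|\beta_1|=N'-1$. List as $\beta_1,\dots,\beta_p$, by nonincreasing length, all multi-indices lying below an element of the support of the family. Put $W_i=\sum_{j\leq i}Rn_{\beta_j}$, $W_0=0$ and $W=W_p$.

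By (8.1), the $W_i$ are sub-bimodules, and $W_i/W_{i-1}\simeq R/\mathfrak a_i$ for a two-sided ideal $\mathfrak a_i$. We claim that $\mathcal IW\subset PW$ for some ideal $\mathcal I\not\subset P$.

Fix $i$. By (8.2), there are $a_l,b_l\in R$ such that $\sum_la_l\,\iota(m_{\beta_j})b_l$ is zero for $j\neq i$, and is some $b\neq0$ for $j=i$. In $\bar R$ we have
$$\delta_\beta(r)=\sum_{\beta'+\beta''=\beta}\iota(m_{\beta'})\,r\,\iota(m_{\beta''}^T),$$
where $T$ is the antipode. So, modulo $P$, the element $\sum_la_l\delta_{\beta_j}(b_lr)$ is zero unless $\beta_j\geq\beta_i$, and it equals $br$ for $j=i$. In particular $b\in\bar R$, and we lift it to $R$.

Since $n_0=0$, we have $\sum_j\sum_la_l\delta_{\beta_j}(b_lr)n_{\beta_j}=0$. Hence $bRW_i\subset PW+W_{i-1}$. Taking the product of the ideals $RbR$ obtained for $i=1,\dots,p$ proves the claim.

*Step 4.* We show by downward induction that $\mathfrak a_i\not\subset P$. By induction, $\mathfrak b=\mathfrak a_p\cdots\mathfrak a_{i+1}$ is not contained in $P$; for $i=p$ take $\mathfrak b=R$. We have $W\mathfrak b\subset W_i$, so
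$$\mathcal IW_i\mathfrak b\subset PW\mathfrak b\subset PW_i.$$
In $W_i/W_{i-1}$ this reads $\mathcal I\mathfrak b\subset P+\mathfrak a_i$. So $\mathfrak a_i\not\subset P$. Since $\mathfrak a_1$ kills $n_{\beta_1}$, the lemma follows. ∎

In both applications, $R$ will be a subalgebra of an algebra $T$ containing a small envelope $A$. It will be stable under $\operatorname{ad}\mathfrak g$, and $\delta$ will be $\operatorname{ad}$. Then $\delta(L)$ generates a small envelope, being a subquotient of $A\otimes_KA^{op}$.

If $(c_\alpha)$ is a finitely supported family in a $T$-bimodule, and each $c_\alpha$ commutes with $R$, then
$$n_\beta=\sum_\alpha m_\alpha c_{\alpha+\beta}\tag{8.3}$$
satisfies (8.1). Indeed, $m_\alpha r=\sum_\gamma\delta_\gamma(r)m_{\alpha-\gamma}$.

If an ideal $\mathcal I$ kills an element $g$, then $\mathcal I^2$ kills $[x,g]$ for $x\in\mathfrak g$. So torsion is preserved by $\operatorname{ad}\mathfrak g$.

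## 9. A minimal envelope is bounded

**Lemma 14.** *There is a small graded envelope $A$, over an algebraically closed field $K$, with the following properties.*

*(i) Every nonzero graded ideal contains $A_+$.*

*(ii) The homogeneous bimodule endomorphisms of $A_+$ span a commutative algebra $Z$. Its nonzero homogeneous elements are invertible, and $Z_0=K$.*

*(iii) There are homogeneous $z_\alpha\in Z$, for $|\alpha|\leq N$, almost all but not all zero, such that $f=\sum z_\alpha m_\alpha$ acts by zero on $A_+$ on both sides.*

*Proof.* Take a small envelope $A_1$ in which monomials $m_{\alpha_1},\dots,m_{\alpha_p}$ of degree $\leq N$ are dependent. Extend scalars so that $K$ is algebraically closed. The elements $s\otimes e^{\deg s}$ generate a small graded envelope in $A_1\otimes K[\Lambda]$. In it,
$$\sum_\sigma\operatorname{sgn}(\sigma)\,m_{\alpha_{\sigma(1)}}u_1m_{\alpha_{\sigma(2)}}\cdots u_{p-1}m_{\alpha_{\sigma(p)}}=0\tag{9.1}$$
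for all $u_i$. Let $A$ be its quotient by a graded ideal which is maximal among those not containing $S$. This gives (i).

Thus $A_+$ is a simple graded bimodule. Also $A_+^2=A_+$, since $\mathfrak g$ is perfect. So $Z$ is commutative and Schur's lemma applies. We have $Z_0=K$ because $K$ is uncountable and $A$ has countable dimension. This gives (ii).

The tuples $(am_{\alpha_i}b)_i$, with $a,b\in A_+$, span a sub-bimodule of $A_+^{\oplus p}$, which is graded after suitable shifts. Suppose that it is everything. Then for any $c_1,\dots,c_p\in A_+$ there are two-sided multiplication operators $\mathcal E_i$ with $\mathcal E_i(m_{\alpha_j})=\delta_{ij}c_i$. Now (9.1) gives $c_1\cdots c_p=0$, which is absurd.

So a nonzero homogeneous map $A_+^{\oplus p}\to A_+$ kills this sub-bimodule. Its components $z_\alpha$ satisfy $A_+fA_+=0$. By (i), $A_+$ has zero annihilator on each side, and (iii) follows. ∎

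We fix this envelope. Let $N'$ be the largest $|\alpha|$ with $z_\alpha\neq0$. Then $1\leq N'\leq N$.

**Lemma 15.** *We have $A_+=A^t\mathfrak g$ for some $t$.*

*Proof.* Assume the contrary. Let $k,c$ be as in Lemma 12.

*Step 1: a filtration.* Fix an integer $\tau\geq2$, and put $r=c(k\tau+1)$. The *short letters* are the elements of $S$, with weight $1$. The *long letters* are the commutators of any length $i\geq1$, with weight $\tau+\max(0,i-r)$.

Let $A^{(t)}$ be spanned by the words in these letters of total weight $\leq t$. It is finite-dimensional. Put $\Phi_t=A^{(t)}\mathfrak g$.

All letters lie in $\mathfrak g$. So $\mathfrak gA^{(t)}=\Phi_t$, and $\Phi$ is a bimodule filtration of $A_+$. Moreover, if $a$ is a word of weight $t$ whose letters all have weight $\geq w$, then
$$[a,\mathfrak g]\subset\Phi_{t-w}.\tag{9.2}$$
Thus $\operatorname{gr}A_+$ is a $\operatorname{gr}A$-bimodule generated by the central subspace $\mathfrak g$. By our assumption, it is nonzero in arbitrarily high degrees.

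*Step 2: long letters do not act nilpotently.* By Lemma 12, $A^{k\tau+1}\subset A^{(k\tau)}$. So any product of $k\tau+1$ short letters vanishes in $\operatorname{gr}A$. It follows that long letters of length $>r+2k\tau$ vanish there too.

In $\operatorname{gr}A$, the bracket of a short letter with a long letter is a long letter or zero. Hence $\operatorname{gr}A$ is spanned by products of at most $k\tau$ short letters followed by a word in long letters.

Let $B$ be the non-unital algebra generated by the long letters in $\operatorname{gr}A$, modulo the annihilator of $\mathfrak g$. We have shown that $B$ is finitely generated and not nilpotent. An ideal maximal among those containing no power of $B$ exists and is prime.

Working outside this prime, we find a long letter $a_1$ and words $b_i$ in long letters such that all the words $a_{i+1}=a_ib_ia_i$ are nonzero in $B$. Choose $g\in\mathfrak g$ with $a_\tau g\neq0$ in $\operatorname{gr}A_+$. Then $a_ig\neq0$ for all $i\leq\tau$.

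Long letters of length $1$ vanish in $\operatorname{gr}A$. So $a_1=[s,y]$, with $s\in S$ and $y$ a long letter whose weight differs from that of $a_1$ by at most $1$.

*Step 3: letting $\tau$ tend to infinity.* Take the ultraproduct of these data over $\tau$. The filtrations of ${}^*A$ and ${}^*A_+$ are indexed by ${}^*\mathbb N$. Coarsen them by identifying indices with finite difference, that is, index them by the ordered group ${}^*\mathbb Z/\mathbb Z$. Let $T$ be the associated graded algebra of ${}^*A$, and $G$ the associated graded bimodule of ${}^*A_+$.

The degree zero part of $T$ contains $A$, and that of $G$ contains ${}^*\mathfrak g$.

The algebra $Z$ acts on $G$ by bimodule endomorphisms. Indeed, if $z\in Z$ and $zS\subset A^j$, then $z\mathfrak g=\sum_s[zs,\mathfrak g]\subset A^j\mathfrak g$. So $z\Phi_t\subset\Phi_{t+j}$ for every $\tau$.

A sequence of words in long letters, one for each $\tau$, defines an element of $T$ whose degree is the class of its weight. Let $R\subset T$ be the smallest unital $K$-subalgebra containing these elements and stable under $\operatorname{ad}\mathfrak g$. Since $\tau$ is now infinite, (9.2) shows that $R$ commutes with ${}^*\mathfrak g$ in $G$.

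Step 2 gives $g\in{}^*\mathfrak g$ and $a_1,a_2,\ldots\in R$ such that $a_ig\neq0$, $a_{i+1}\in a_iRa_i$ and $a_1\in\delta(L)R$. The annihilator of $g$ in $R$ is a two-sided ideal.

Let $P$ be maximal among the ideals which contain this annihilator and contain no $a_i$. Then $P$ is prime, it does not contain $\delta(L)R$, and $g$ is not torsion.

*Step 4.* Let $y\in{}^*\mathfrak g$. We have
$$ym_\alpha=\sum_{\beta+\gamma=\alpha}m_\beta y^\gamma,\qquad y^\gamma=\operatorname{ad}(m_\gamma^T)y.$$
The equation $yf-fy=0$ therefore reads
$$\sum_\beta m_\beta c_\beta=0,\qquad c_\beta=\sum_{\gamma\neq0}z_{\beta+\gamma}y^\gamma.$$
The $c_\beta$ commute with $R$ in $G$, and they vanish for $|\beta|\geq N'$. Apply the Main Lemma to the family (8.3). For $|\beta|=N'-1$, it shows that $c_\beta=\sum_iz_{\beta+e_i}[y,x_i]$ is torsion.

The $\zeta\in Z\otimes L$ such that $[\zeta,y]$ is torsion for all $y\in{}^*\mathfrak g$ form an ideal of the $Z$-algebra $Z\otimes L$. This ideal contains the elements $\sum_iz_{\beta+e_i}\otimes x_i$, and one of these has an invertible coefficient. By (1.1) it is all of $Z\otimes L$. So ${}^*\mathfrak g=\sum_s[s,{}^*\mathfrak g]$ consists of torsion elements. This contradicts the choice of $g$. ∎

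**Lemma 16.** *We have $A\simeq M_p(Q)$, where $Q$ has centre $K$ and $\Gamma\neq0$. The support of $A$ lies within bounded distance of the support of $L$.*

*Proof.* The centre of $\mathfrak g$ embeds in $Z$, so $\mathfrak g$ is bounded. By Lemma 15, $A$ is bounded. The statement on supports follows from Lemma 15 and $\mathfrak g=\sum_s[s,\mathfrak g]$.

The left module $A_+$ is finitely generated, so it has a simple graded quotient. This quotient is faithful, by Lemma 14(i) and $A_+^2=A_+$. By Lemma 10, $A=M_p(Q)$. Hence $A=A_+$, and $Z$ is the centre of $A$. Since $L$ is infinite-dimensional, $\Gamma\neq0$.

By (1.1), $Z\otimes L$ embeds in $A/Z$, so it is bounded. If $Z\neq K$, its support is an infinite subgroup of $\Gamma$. Some coset of this subgroup then meets the support of $L$ infinitely often. So $Z\otimes L$ has an infinite-dimensional component, a contradiction. ∎

## 10. The Lie algebra fills its envelope

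For $\mu\in{}^*\Gamma$, put
$$A(\mu)=\bigoplus_{a\in\Lambda}({}^*A)_{\mu+a}=({}^*K\otimes A)e^\mu,\qquad\mathfrak g(\mu)=\bigoplus_{a\in\Lambda}({}^*\mathfrak g)_{\mu+a}.$$
By Lemma 16, $\mathfrak g(\mu)\neq0$. Also $\mathfrak g(\mu)=\sum_s[s,\mathfrak g(\mu)]$.

Let $\ell:\Lambda\to\mathbb R$ be additive and nonzero on $\Gamma$. Let $B^+$ and $B^-$ be the associative subalgebras of $A$ generated by the $\mathfrak g_\lambda$ with $\ell(\lambda)>0$ and with $\ell(\lambda)<0$ respectively.

**Lemma 17.** *For any field $K'\supset K$ and any nonzero homogeneous $v\in K'\otimes A$, the set $B^+vB^-$ spans $K'\otimes A$.*

*Proof.* Put $\Sigma^\pm=\{\gamma\in\Gamma:M_p(K)e^\gamma\subset B^\pm\}$. These are semigroups. It suffices to prove that $\Sigma^++\Sigma^-=\Gamma$.

*Step 1.* Let $\mathcal C\subset\Gamma\otimes\mathbb R$ be a nonempty open cone on which $\ell>0$, and let $E\subset\Gamma$ be finite. We show that $\gamma+E\subset\Sigma^+$ for some $\gamma\in\mathcal C\cap\Gamma$.

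Let $\mu$ be an infinite multiple of an element of $\mathcal C\cap\Gamma$. Put $M=\mathfrak g(\mu)$, $R_+=\bigoplus_{j\geq1}M^j$ and $R={}^*K\oplus R_+$.

The space $AM=MA$ is a nonzero graded sub-bimodule of $A(\mu)$, so it equals $A(\mu)$. Hence $M^j\neq0$ for all $j$.

The ring ${}^*A$ embeds in a matrix ring over a division ring. By Levitzki's theorem, a multiplicative semigroup of nilpotent elements in such a ring is nilpotent [Kp]. So $R_+$ contains a non-nilpotent element, and $R$ has a prime ideal $P$ not containing $M$. Note that $M\subset\delta(L)R$.

The $z_\alpha$ of Lemma 14 are now scalars. Apply the Main Lemma to the images in $G={}^*A/R$ of the elements $n_\beta=\sum_\alpha z_{\alpha+\beta}m_\alpha$. It shows that some noncentral element of $\mathfrak g$ is torsion in $G$. The torsion elements of $\mathfrak g$ form an ideal, so all of $\mathfrak g$ is torsion.

Therefore $\mathcal I=\{r\in R_+:rS\subset R\}$ is not contained in $P$. Since $[S,R]\subset R$, it is a graded two-sided ideal, and $S\mathcal I\subset R$. It follows that $A^t\mathcal I^{2t}A^t\subset R$ for every $t$.

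Take $t$ large, and a nonzero homogeneous $w\in\mathcal I^{2t}$. Multiplying $w$ by matrix units and by the $e^a$, $a\in E$, we find $j\geq1$ and $\gamma\in j\mu+\Gamma$ such that
$$M_p({}^*K)e^{\gamma+a}\subset M^j\subset{}^*B^+\qquad(a\in E).$$
Since $\gamma\in{}^*\mathcal C$, the assertion follows by Łoś's theorem.

*Step 2.* The same holds for $\Sigma^-$. So the semigroup $\Sigma^++\Sigma^-$ generates $\Gamma$ as a group and lies in no closed half-space. A subsemigroup of a lattice which lies in no closed half-space is a group. ∎

**Lemma 18.** *We have $\mathfrak g=[A,A]$, and so $K\otimes L\simeq\mathfrak{sl}_p(Q)$.*

*Proof.* Suppose that $\mathfrak g$ has infinite codimension in $A$. Then $\mathfrak g(\gamma)\neq A(\gamma)$ for some $\gamma\in{}^*\Gamma\setminus\Gamma$.

Since $Q$ has centre $K$, the map $\gamma'\mapsto\chi(\gamma',\cdot)$ is injective on $\Gamma$. So the character $\chi(\gamma,\cdot):\Gamma\to{}^*K$ takes a value outside $K$. That value is transcendental over $K$.

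Extend the character to $z:\Lambda\to({}^*K)^\times$. Choose a real valuation $\nu$ of ${}^*K$, trivial on $K$, such that $\ell=\nu\circ z$ is nonzero on $\Gamma$.

Let $\epsilon$ be as in Lemma 10(ii), and write $\mathfrak g(\gamma)=Y\epsilon$. Then $Y$ is a proper nonzero graded subspace of ${}^*K\otimes A$. It is stable under
$$v\mapsto xv-z(a)vx\qquad(x\in\mathfrak g_a).$$

Reduce each component of $Y$ modulo the valuation. We get a graded subspace $\bar Y\subset K'\otimes A$ over the residue field $K'$, with the same dimensions. If $\ell(a)>0$, the map above reduces to $v\mapsto xv$. If $\ell(a)<0$, it reduces to $v\mapsto-vx$ after division by $z(a)$. So $B^+\bar YB^-\subset\bar Y$, contradicting Lemma 17.

Thus $[A,A]/\mathfrak g$ is a finite-dimensional $\mathfrak g$-module. It is trivial, because $\mathfrak g$ has no nonzero finite-dimensional quotient. So $\mathfrak g$ is an ideal of $[A,A]$.

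The ring $A$ is simple. By Herstein's theorem [H], every proper ideal of $[A,A]$ is central. Hence $\mathfrak g=[A,A]$. Finally, $[A,A]\cap K=0$. ∎

## 11. Proof of Theorem 2

We return to the original lattice $\Lambda$. The next lemma does not use finite generation. Together with Lemma 18, it proves Theorem 2.

**Lemma 19.** *Suppose that $K\otimes L\simeq\mathfrak{sl}_p(Q)$ as $\Lambda_1$-graded algebras, where $Q$ is a quantum torus with centre $K$. Then $\mathcal L\simeq\mathfrak{sl}_{p'}(Q')$ for a quantum torus $Q'$ over $\mathbb C$.*

*Proof.* Write $Q$ in the basis of ordered monomials in generators of $\Gamma$. Adjoin to $\mathbb C$ the values of $\chi$, the inverses of the nonzero elements $1-\chi(\gamma,\gamma')$, and the matrix entries of the isomorphism and of its inverse. Map this countably generated algebra to $\mathbb C$. We may thus assume $K=\mathbb C$. Then $A=M_p(Q)=\mathbb C\oplus L$.

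Write $\bar\Lambda=\Lambda_1\times F$ with $F$ finite. A character of $F$ defines an automorphism $\phi$ of $L$ preserving the $\Lambda_1$-grading. Extend it by the identity on $\mathbb C$.

We use Brešar's theorem [Br] in the following case. A Lie automorphism of a simple unital ring of characteristic zero, infinite-dimensional over its centre, agrees on commutators with a homomorphism or with the negative of an anti-homomorphism.

Since $L$ generates $A$, the map attached to $\phi$ is unique, linear, bijective and graded. The second alternative would give $\chi^2=1$ by Lemma 10(iii). That is impossible, since $\Gamma\neq0$ and $Q$ has centre $\mathbb C$.

So the $\bar\Lambda$-grading extends to $A$. The algebra $\pi^*A$ is unital and simple graded, with finite-dimensional components. By Lemma 10(i), it is some $M_{p'}(Q')$. Finally, $\mathcal L=\pi^*[A,A]=[\pi^*A,\pi^*A]$. ∎

# Chapter III. Algebras satisfying $(\mathcal F)$

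## 12. Finitely generated sections

**Lemma 20.** *(i) If some $h\in\mathcal L_0$ is not locally ad-nilpotent, then $(\mathcal F)$ holds.*

*(ii) Assume $(\mathcal F)$, and let $E\subset\Lambda$ be finite. There are a finitely generated graded subalgebra $H'$ and a graded ideal $P$ of $H'$ such that $H'/P$ is simple graded, and $\mathcal L_\lambda\subset H'$, $\mathcal L_\lambda\cap P=0$ for all $\lambda\in E$.*

*Proof.* (i) Let $\mathcal L=\mathcal L^0\oplus\mathcal L^1$ be the Fitting decomposition for $\operatorname{ad}h$. Since $[\mathcal L^0,\mathcal L^1]\subset\mathcal L^1$, the space $\mathcal L^1+[\mathcal L^1,\mathcal L^1]$ is a nonzero graded ideal. So $h$ lies in the subalgebra generated by finitely many components $\mathcal L^1_\lambda$. This subalgebra is perfect, because $\mathcal L^1_\lambda=[h,\mathcal L^1_\lambda]$.

(ii) Put $\mathcal M=[H,\mathcal L]$. Since $H$ is perfect, $\mathcal M=[H,\mathcal M]$. Hence $[\mathcal L,\mathcal M]\subset\mathcal M+[\mathcal M,\mathcal M]$. The subalgebra generated by $\mathcal M$ is therefore an ideal, so it is $\mathcal L$.

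For homogeneous $z_1,\dots,z_j$, let $H'$ be generated by $H$ and the spaces $[H,z_i]$. It is finitely generated. Since $[H,z_i]\subset[H,[H,z_i]]$, it is generated by $H$ as an ideal, and so it is perfect. These subalgebras exhaust $\mathcal L$.

Each nonzero $\mathcal L_\lambda$ is a finite-dimensional simple $U_0$-module. So for $H'$ large enough, every $\mathcal L_\lambda$ with $\lambda\in E$ lies in $H'$, and each of its nonzero elements generates an ideal of $H'$ containing $H$. Any maximal graded ideal $P$ of $H'$ then has the required properties. ∎

**Lemma 21.** *There is a constant $D(n,d)$ with the following property. If a multiloop algebra $\pi^*\mathfrak s$ has multiplicities $\leq d$, then $\dim\mathfrak s\leq D(n,d)$ or $\pi^*\mathfrak s\simeq\mathfrak{sl}_p(Q)$.*

*Proof.* We may assume that $\mathfrak s$ is classical of large rank. Then it is the derived algebra of the skew elements of an algebra with involution $(R,*)$. Here $R=M_j(\mathbb C)$, or $R=M_j(\mathbb C)\times M_j(\mathbb C)^{op}$ with the exchange involution. Since $\operatorname{Aut}\mathfrak s=\operatorname{Aut}(R,*)$, the grading extends to $(R,*)$; see [EK, Chapter 3].

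If $R$ is not simple graded, its two factors are graded. Then $\pi^*\mathfrak s$ is the derived algebra of $\pi^*M_j(\mathbb C)$, and Lemma 10(i) applies.

Otherwise $A=\pi^*R$ is some $M_p(Q)$, and $\chi^2=1$ by Lemma 10(iii). So $A$ has rank at most $2^np^2$ over its centre, and $j^2\leq2^np^2$. It remains to bound $p$.

The involution permutes the simple factors of $A_0$. If it fixes the factors corresponding to $g_a$ and $g_b$, then $2(g_a-g_b)\in\Gamma$. So it fixes at most $2^n$ factors.

A fixed factor of size $>1$, or a pair of exchanged factors, contributes at least half its total size to the dimension of the skew part of $A_0$. That dimension is at most $d+1$. Hence $p\leq2^n+2(d+1)$. ∎

## 13. Proof of Theorem 3

The algebra $L$, graded by $\Lambda_1$, inherits $(\mathcal F)$. Apply Lemma 20(ii) to it, for an increasing sequence of finite sets exhausting $\Lambda_1$.

We obtain finitely generated simple graded algebras $L^{(i)}$. Their multiplicities are bounded by those of $L$, and they agree with $L$ on larger and larger sets of degrees. With $K={}^*\mathbb C$, the algebra $K\otimes L$ is the direct sum, over $\lambda\in\Lambda_1$, of the ultraproducts of the $L^{(i)}_\lambda$.

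Theorems 1 and 2 apply to the $L^{(i)}$. There are three cases.

If almost all $L^{(i)}$ are of Cartan type, then $K\otimes L$ is a graded subalgebra of $\operatorname{Der}K[\Lambda_1]$. The fields vanishing at the identity form a proper subalgebra of finite codimension. So $L$ is geometric, which is excluded.

If almost all are multiloop algebras $\pi_i^*\mathfrak s_i$ with $\dim\mathfrak s_i$ bounded, then $K\otimes L$ has a nonzero finite-dimensional quotient. This is also excluded.

By Lemma 21, the remaining case is that $L^{(i)}=[A_i,A_i]$ for almost all $i$, with $A_i=M_{p_i}(Q_i)$. The multiplicities of $A_i$ exceed those of $L^{(i)}$ by at most $1$.

Taking ultraproducts degree by degree gives a bounded associative algebra $A=Z\oplus(K\otimes L)$. Here $Z$ is central, its nonzero homogeneous elements are invertible, and $[A,A]=K\otimes L$. The trace form of Section 6 remains nondegenerate. Since $Z$ acts in the centroid of $K\otimes L$, we have $Z=K$.

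Let $J\neq0$ be a graded ideal of $A$. If $[J,L]=0$, then $J\subset K$, so $J=A$. Otherwise $J\supset K\otimes L$, and the trace form shows that $1\in J$. So $A$ is simple graded. By Lemma 10(i), $A=M_p(Q)$, and $Q$ has centre $K$.

Lemma 19 now gives $\mathcal L\simeq\mathfrak{sl}_{p'}(Q')$. This proves Theorem 3, and with it the Main Theorem. ∎
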